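\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\def\vol{{\rm vol}}
\def\Fr{{\rm Fr}}
\def\ord{{\rm ord}}
\def\CO{{\mathcal O}}
\def\CF{{\mathcal F}}
\def\CG{{\mathcal G}}
\def\mQ{{\mathbb Q}}
\def\mP{{\mathbb P}}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}

\begin{document}
\title{The Bogomolov--Miyaoka--Yau inequality in positive characteristic, up to universal homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective surface in characteristic $p$. We show that $X$ is universally homeomorphic to a normal surface of volume at most $\frac{(p+1)^2}{p}\max(c_2(X),0)$. No lifting or ordinarity hypothesis is needed, and the result extends to normal projective and normal affine surfaces. We deduce a finiteness theorem for surfaces of bounded Euler characteristic over a finite field. We also prove that $c_1^2\leq\frac{(p+1)^2}{p}c_2$ for minimal surfaces of general type whose volume is not lowered by any purely inseparable morphism. This inequality allows rational double points with free tangent module, and in that generality equality occurs for every $p$.
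\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. A {\it surface} will be a normal integral variety of dimension two over $k$, either projective or affine. We write $e(\cdot)$ for the $\ell$-adic Euler characteristic with compact support, so that $e(X)=c_2(X)$ when $X$ is smooth and projective. A {\it quotient} of a surface $X$ is a surface $X'$ with a finite, surjective and purely inseparable $k$-morphism $X\to X'$. Such a morphism is a universal homeomorphism, and hence $e(X')=e(X)$.

If $X$ is projective, put $\bar X=X$. If $X$ is affine, let $\bar X\supset X$ be a projective surface such that $\bar X\setminus X$ is the support of an ample Cartier divisor. Choose a resolution $Y\to\bar X$ for which the union $D$ of the exceptional curves and of the preimage of $\bar X\setminus X$ has simple normal crossings. We call $(Y,D)$ a {\it model} of $X$ and set
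$$\vol(X):=\vol(K_Y+D)=\lim_{m\to\infty}2\,h^0(Y,m(K_Y+D))/m^2.$$
The sections counted here are the pluricanonical forms that are regular on the smooth locus of $X$ and have at most logarithmic poles along all divisorial valuations. So $\vol(X)$ does not depend on the model. We always have $\vol(K_Y)\leq\vol(X)$. If $X$ is projective with at most rational double points and $K_X$ is nef, then $\vol(X)=K_X^2$. Finally, put
$$\beta_p:=\frac{(p+1)^2}{p}.$$

Our main result is the following.

\begin{theor}\label{THA}
Every surface $X$ has a quotient $X'$ such that
$$\vol(X')\leq\beta_p\cdot\max(e(X),0).$$
\end{theor}

The right-hand side is an invariant of the given surface $X$, and not of a resolution of $X'$. This is what makes the following consequence possible.

\begin{cor}\label{COR}
Let $k_0$ be a finite field and let $N$ be an integer. There is a finite set $\mathcal L$ of function fields over $k_0$ with the following property. Let $X$ be a normal, projective, geometrically integral surface over $k_0$ with $e(X_{\bar k_0})\leq N$. Then $k_0(X)$ is a finite purely inseparable extension either of a member of $\mathcal L$, or of the function field of a smooth projective surface that is not of general type.
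\end{cor}

In particular, this applies to the surfaces with a given zeta function.

Call $X$ {\it volume minimising} if $\vol(X')\geq\vol(X)$ for all its quotients $X'$. Every surface has a volume minimising quotient (see section \ref{pTHA}). For such surfaces we have a sharp inequality between Chern numbers.

\begin{theor}\label{THB}
Consider projective surfaces $X$ with at most rational double points, such that $T_X$ is locally free and $K_X$ is nef and big. (This includes all smooth minimal surfaces of general type.)

{\rm (a)} If $K_X^2>\beta_p\,c_2(T_X)$, then $X$ has a quotient of degree $p$ and of volume at most $(4/\beta_p)K_X^2\leq\frac89K_X^2$. In particular, if $X$ is volume minimising then
$$K_X^2\leq\beta_p\,c_2(T_X).$$

{\rm (b)} For every $p$, there is such a surface that is volume minimising, has ample canonical bundle and satisfies $K_X^2=\beta_p\,c_2(T_X)$.
\end{theor}

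The dependence on $p$ in Theorem \ref{THA} is also unavoidable.

\begin{theor}\label{THC}
{\rm (a)} For every odd $p$ there is a projective surface $X$ with $e(X)>0$, all of whose quotients have volume $>\frac p2\,e(X)$.

{\rm (b)} For every sufficiently large $p$ there is a smooth projective surface $X$, with $K_X$ ample and $c_2(X)>0$, such that $\vol(K_Y)>\frac{\sqrt p}{5}\,c_2(X)$ for every resolution $Y$ of every quotient of $X$.
\end{theor}

Thus for odd $p$ the best constant in Theorem \ref{THA} lies between $p/2$ and $p+2+1/p$. We do not determine it exactly, and we do not know whether a smooth surface can give equality in Theorem \ref{THB}.

Here is the context of these results. Over the complex numbers, a minimal surface of general type satisfies $c_1^2\leq3c_2$ \cite{Mi77,Yau}. In characteristic $p$, no function of $c_2$ bounds $c_1^2$: Szpiro \cite{Sz} pulled back a smooth non-isotrivial family of curves by powers of the Frobenius of the base, which fixes $c_2$ and makes $c_1^2$ tend to infinity. It is a long-standing problem to find what inequality survives and what obstructs it. See \cite[\S1.1]{Jo}, where these questions are listed and the first is traced to Shepherd-Barron \cite{SBb}. Parshin's proposal to require a reduced Picard scheme was refuted by Jang \cite{Ja}. Urz\'ua \cite{Ur} showed that $c_1^2/c_2$ is dense in $[2,\infty)$ even for simply connected surfaces with $H^1(\CO)=0$.

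The known upper bounds require additional hypotheses. Langer \cite{La15,La16} proved the classical inequality, for $p\geq3$, and logarithmic versions of it, under liftability modulo $p^2$. Hodge--Witt surfaces and Mazur--Ogus surfaces satisfy $c_1^2\leq5c_2+6b_1$ \cite{Jo}. The unconditional inequality $c_1^2\leq32\chi(\CO)$ of Gu, Sun and Zhou \cite{GSZ} is equivalent to $c_2\geq-\frac58c_1^2$, so it gives no upper bound for $c_1^2$ in terms of $c_2$.

The closest earlier work is that of Shepherd-Barron \cite{SBb}. He studied the foliation defined by an unstable cotangent bundle. He proved that a minimal surface of general type is uniruled if $c_2<0$, and is inseparably dominated by a surface of special type if $c_2=0$. The latter statement is the case $c_2=0$ of Theorem \ref{THA}. For $c_2>0$, Theorem \ref{THA} shows that purely inseparable morphisms are the only reason why $c_1^2$ is not bounded linearly by $c_2$.

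{\bf Outline of the paper.} If $c_1^2>\beta_pc_2$, the cotangent bundle is so unstable that its Harder--Narasimhan filtration defines a $p$-closed foliation. The quotient by this foliation has smaller volume, and one would like to repeat the operation. The difficulty is that the quotient can be badly singular, and its resolution can have a much larger $c_2$. We therefore place all exceptional curves in the boundary. The logarithmic second Chern number is then at most $e(X)$, which never changes. In exchange, $K_Y+D$ acquires a negative part, whose self-intersection is not controlled by $e(X)$. We remove the uncontrolled portion by elementary transformations of Frobenius pull-backs of $\Omega_Y(\log D)$, chosen so as to preserve $c_2$.

The extremal surfaces carry a twisted vector field $\partial$ such that $\partial$ and $\partial^p$ form a basis of the tangent sheaf. We construct them as wildly ramified covers of abelian surfaces, branched along the curve where $\partial\wedge\partial^p$ vanishes.

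Several of the tools are standard. Quotients by foliations are treated in \cite{RS,Ek87}, and Lemma \ref{BOG} is the form of Bogomolov's theorem found in \cite{SBa}. The use of the Zariski decomposition in logarithmic Chern inequalities goes back to Miyaoka \cite{Mi84}. Repeated division by $p$-closed pieces of a Harder--Narasimhan filtration is used for abelian varieties over function fields in \cite{Ro,Yu}. The divisor of $\partial\wedge\partial^p$ is studied in \cite{Me}.

Section \ref{sIR} states three intermediate results. They are proved in section \ref{pIR}, after the preparations of section \ref{sFol}. Sections \ref{pTHA}, \ref{pTHB} and \ref{pTHC} contain the proofs of the theorems.

{\bf Notation.} We write $\Fr$ for the absolute Frobenius morphism, and $M\succeq M'$ if $M-M'$ is pseudoeffective. For a vector bundle $W$ of rank two, we put $\delta(W):=c_1(W)^2-4c_2(W)$.

A {\it foliation} $\CF$ on a surface $Z$ is a one-dimensional $k(Z)$-subspace of ${\rm Der}_k(k(Z))$. It is {\it $p$-closed} if it is stable under $p$-th powers. Let $D$ be a reduced divisor on $Z$. Working outside the finitely many singular points of $Z$ and $D$, we define Weil divisor classes by
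$$\CO(-K_{\CF,D})=\CF\cap T_Z(-\log D),\qquad N_{\CF,D}=K_Z+D-K_{\CF,D}.$$
Thus $\CO(N_{\CF,D})$ is the annihilator of $\CF$ in $\Omega_Z(\log D)$. A curve is {\it invariant} if, at its generic point, its ideal is stable under $\CF\cap T_Z$.

\section{Intermediate results}\label{sIR}

Let $(Y,D)$ be a model of a surface $X$ and let $P$ be a nef $\mQ$-divisor on $Y$. Two vector bundles on $Y$ will be called {\it $P$-equivalent} if they are isomorphic outside finitely many curves $C$ with $P\cdot C=0$.

\begin{prop}\label{STEP}
Suppose that $v:=P^2=(K_Y+D)\cdot P>0$. Suppose that for some $n\geq0$ there is a vector bundle $W$, $P$-equivalent to $\Fr^{n*}\Omega_Y(\log D)$, with
$$\delta(W)>p^{2n}(1-4/\beta_p)\,v.$$
Then there is a unique foliation $\CF$ with $N_{\CF,D}\cdot P>pv/(p+1)$. It is $p$-closed, and the corresponding quotient $X'$ satisfies $\vol(X')\leq4v/\beta_p$.
\end{prop}

\begin{prop}\label{BUN}
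Suppose that $\vol(X)>0$ and let $P$ be the positive part of the Zariski decomposition of $K_Y+D$. There are vector bundles $W_n$, $P$-equivalent to $\Fr^{n*}\Omega_Y(\log D)$, such that
$$\lim_{n\to\infty}\delta(W_n)/p^{2n}\geq\vol(X)-4e(X).$$
\end{prop}

The third result bounds the volumes of all the quotients of a surface from below.

\begin{prop}\label{LOW}
Let $X$ be a projective surface with a foliation $\CF$. Let $A,B$ be nef $\mQ$-Cartier $\mQ$-divisors on $X$, and let $\epsilon\in\{0,1\}$. Suppose that the following holds for every birational morphism $\mu:Z\to X$ from a $\mQ$-factorial projective surface, where $D$ is $\epsilon$ times the reduced exceptional divisor:
\begin{itemize}
\item[{\rm (i)}] $K_Z+D\succeq\mu^*(A+B)$ and $N_{\CF,D}\succeq\mu^*A$;
\item[{\rm (ii)}] if $\CF$ is $p$-closed, then $K_{\CF,D}\succeq\mu^*B$.
\end{itemize}
Let $(Y',D')$ be a model of a quotient of $X$. Then either
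$$\vol(K_{Y'}+\epsilon D')\geq(p^nA+B)^2/p^n\quad\text{for some }n\geq0,$$
or $\CF$ is $p$-closed and $\vol(K_{Y'}+\epsilon D')\geq pB^2$.
\end{prop}

\section{Foliations and vector bundles of rank two}\label{sFol}

Let $Z$ be a surface and let $L=k(Z)$. Taking fields of constants gives a bijection between the $p$-closed foliations and the fields $L'$ with $L^p\subsetneq L'\subsetneq L$. Each such field defines a quotient $Z\to Z/\CF$ of degree $p$. See \cite{RS,Ek87}.

\begin{lemma}\label{FOL}
Let $Z$ be a projective surface, $D$ a reduced divisor and $\CF$ a foliation.

{\rm (a)} If $\CG\neq\CF$ is another foliation, the class $K_{\CG,D}-N_{\CF,D}$ is effective.

{\rm (b)} If $\CF$ is not $p$-closed, the class $pK_{\CF,D}-N_{\CF,D}$ is effective.

{\rm (c)} Suppose that $\CF$ is $p$-closed. Let $\pi:Z\to Z'=Z/\CF$ be the quotient and let $D'$ be the reduced image of $D$. Then
$$\pi^*(K_{Z'}+D')\sim K_Z+D+(p-1)K_{\CF,D}.$$
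\end{lemma}
\begin{proof}
We may remove finitely many points, so that there is an exact sequence
$$0\to\CO(-K_{\CF,D})\to T_Z(-\log D)\to\CO(-N_{\CF,D})\to0.$$
In (a), the induced map $\CO(-K_{\CG,D})\to\CO(-N_{\CF,D})$ is non-zero. For (b), recall Hochschild's formula
\begin{equation}\label{HOCH}
(g\partial)^p=g^p\partial^p+(g\partial)^{p-1}(g)\,\partial.
\end{equation}
Since $T_Z(-\log D)$ is stable under $p$-th powers, $\partial\mapsto\partial^p$ induces a linear map $\CO(-pK_{\CF,D})\to\CO(-N_{\CF,D})$. It is non-zero if $\CF$ is not $p$-closed.

For $D=0$, (c) is the canonical bundle formula of \cite{RS,Ek87}. If $C$ is a prime divisor with image $C'$, then $\pi^*C'=C$ when $C$ is invariant and $\pi^*C'=pC$ otherwise \cite{RS}. The general case follows, because $K_{\CF,D}-K_{\CF,0}$ is the sum of the non-invariant components of $D$.
\end{proof}

\begin{lemma}\label{BOG}
Let $W$ be a vector bundle of rank two on a smooth projective surface $Y$, with $\delta(W)>0$. Let $P$ be a nef $\mQ$-divisor with $P^2>0$. For all large $m$ there is an invertible subsheaf $L\subset\Fr^{m*}W$ such that
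$$(2L-p^mc_1(W))\cdot P\geq p^m\sqrt{\delta(W)\,P^2}.$$
\end{lemma}
\begin{proof}
Let $\mathcal E$ be the endomorphism bundle of $\Fr^{m*}W$. By Riemann--Roch, $\chi(\mathcal E)=p^{2m}\delta(W)+4\chi(\CO_Y)$. By Serre duality, for large $m$ there is $M\in\{0,K_Y\}$ with $h^0(\mathcal E(M))>h^0(M)+h^0(2M)$. The trace and the determinant are given on $H^0(\mathcal E(M))$ by $h^0(M)+h^0(2M)$ homogeneous polynomials. Hence $\mathcal E(M)$ has a non-zero nilpotent section.

Let $L$ be its kernel. Write $\Fr^{m*}W/L=L'\otimes I$, with $L'$ invertible and $I$ an ideal of finite colength. The section gives a non-zero map $L'\to L(M)$, so $(L-L')\cdot P\geq-M\cdot P$. On the other hand $c_2(\Fr^{m*}W)\geq L\cdot L'$, so $(L-L')^2\geq p^{2m}\delta(W)$. The Hodge index theorem gives $|(L-L')\cdot P|\geq p^m\sqrt{\delta(W)P^2}$. For large $m$, the first inequality forces $(L-L')\cdot P$ to be positive.
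\end{proof}

\section{Proofs of the results of section \ref{sIR}}\label{pIR}

\subsection{Proof of Proposition \ref{STEP}}

Put $V=\Omega_Y(\log D)$. Say that an invertible subsheaf $L\subset\Fr^{j*}V$ is {\it large} if
$$L\cdot P>p^j\cdot\frac{pv}{p+1}.$$
Degrees with respect to $P$ are not affected by curves $C$ with $P\cdot C=0$. Since $1-4/\beta_p=(\frac{p-1}{p+1})^2$, Lemma \ref{BOG} applied to $W$ shows that some $\Fr^{j*}V$ has a large subsheaf $L$. Choose $j$ minimal and $L$ saturated.

Suppose that $j>0$. By Cartier descent and the minimality of $j$, the sheaf $L$ is not stable under the canonical connection. Its second fundamental form is a non-zero map $L\to L'\otimes\Omega_Y$, where $L'=p^jc_1(V)-L$. So $L-L'$ embeds in $\Omega_Y\subset V$, and
$$(L-L')\cdot P>p^j\,\frac{p-1}{p+1}\,v\geq\frac{pv}{p+1}.$$
This contradicts the minimality of $j$. Hence $j=0$, and $L=N_{\CF,D}$ for a foliation $\CF$.

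For $\CG\neq\CF$, Lemma \ref{FOL} (a) gives $(N_{\CF,D}+N_{\CG,D})\cdot P\leq v$. This proves uniqueness. Put $b=K_{\CF,D}\cdot P$. Then $b<v/(p+1)$, so $pb<N_{\CF,D}\cdot P$. By Lemma \ref{FOL} (b), $\CF$ is $p$-closed.

Let $\pi:Y\to Y'=Y/\CF$ be the quotient and let $D'$ be the image of $D$. As Frobenius factors through $\pi$, we have $P=\pi^*P'$ for a nef $\mQ$-Cartier divisor $P'$, and $P'^2=v/p$. Take a log resolution $\rho:Y''\to Y'$ of $(Y',D')$, and let $D''$ be the union of the strict transform of $D'$ and of the exceptional curves. Then $(Y'',D'')$ is a model of $X'$. By the projection formula and Lemma \ref{FOL} (c),
$$(K_{Y''}+D'')\cdot\rho^*P'=(K_{Y'}+D')\cdot P'=\frac{v+(p-1)b}{p}<\frac{2v}{p+1}.$$
We may assume that $\vol(X')>0$. Let $P''$ be the positive part of $K_{Y''}+D''$, so that $P''^2=\vol(X')$. The Hodge index theorem gives
$$\sqrt{\vol(X')\cdot v/p}\leq P''\cdot\rho^*P'\leq(K_{Y''}+D'')\cdot\rho^*P'.$$
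Hence $\vol(X')\leq4pv/(p+1)^2$.\qed

\subsection{Proof of Proposition \ref{BUN}}

Run the minimal model program for $(Y,D)$ \cite{Ta}. It yields a birational morphism $g:Y\to Z$ such that, with $\Delta=g_*D$, the pair $(Z,\Delta)$ is dlt and $P=g^*(K_Z+\Delta)$. The divisor $K_Y+D-P$ is effective, and its support is the whole exceptional locus of $g$. In particular, $g$ is an isomorphism over the nodes of $\Delta$.

Let $h:Y_1\to Z$ be the minimal resolution; $g$ factors through $h$. We use the classification of dlt surface pairs with reduced boundary, which holds in every characteristic \cite[\S3.3]{Ko}:
\begin{itemize}
\item On the smooth locus of $Z$, the divisor $\Delta$ has simple normal crossings.
\item Over a singular point of $Z$ on $\Delta$, the exceptional curves of $h$ form a chain of smooth rational curves. The strict transform of $\Delta$ meets the chain once, transversally, on an end component.
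\item Over a singular point of $Z\setminus\Delta$, they form a tree of smooth rational curves with at most three ends.
\end{itemize}
The union $D_1$ of these curves and of the strict transform of $\Delta$ has simple normal crossings.

{\it Step 1: we have $e(Z\setminus\Delta)\leq e(X)$.} For $z\in Z$, let $\Phi=g^{-1}(z)$ and let $n_z$ be the number of connected components of $D$ contained in $\Phi$. We claim that
$$e(\Phi\setminus D)\geq1-n_z\ \text{ if }z\notin\Delta,\qquad e(\Phi\setminus D)\geq-n_z\ \text{ if }z\in\Delta.$$
This is clear if $\Phi$ is a point. Otherwise $\Phi$ is a tree of $t$ smooth rational curves, and $e(\Phi)=t+1$. If $\Phi\cap D$ has $c$ connected components, then $e(\Phi\cap D)\leq t+c$, so $e(\Phi\setminus D)\geq1-c$. A component of $\Phi\cap D$ that misses the strict transform of $\Delta$ is a connected component of $D$. Since $z$ is not a node of $\Delta$, this strict transform meets $\Phi$ in one point if $z\in\Delta$, and in none otherwise. The claim follows.

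By additivity, $e(Y\setminus D)\geq e(Z\setminus\Delta)-\sum_zn_z$. Now $Y\setminus D\simeq X\setminus\Sigma$ for a finite set $\Sigma$. The connected components of $D$ are the fibres over $\Sigma$ and, if $X$ is affine, the preimage of $\bar X\setminus X$. The latter supports a nef and big divisor, so $g$ does not contract it. Thus $\sum_zn_z\leq\#\Sigma$, which completes Step 1.

{\it Step 2: the singular points off $\Delta$.} Let $r$ be their number and put $V_1=\Omega_{Y_1}(\log D_1)$. Then
\begin{equation}\label{C2}
c_2(V_1)=e(Y_1\setminus D_1)=e(Z\setminus\Delta)-r\leq e(X)-r.
\end{equation}
Write
$$K_{Y_1}+D_1=h^*(K_Z+\Delta)+N'+N'',$$
where $N'$ lies over the singular points on $\Delta$ and $N''$ over the others. The three summands are mutually orthogonal. The coefficients of $N'$ and $N''$ are log discrepancies on the minimal resolution, so they lie in $(0,1]$. Write $N''=\sum a_iE_i$ and let $\nu_i$ be the valency of $E_i$ in its tree. By adjunction,
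\begin{equation}\label{NEG}
-N''^2=-(K_{Y_1}+D_1)\cdot N''=\sum a_i(2-\nu_i)\leq3r.
\end{equation}

{\it Step 3: the singular points on $\Delta$.} Let $T$ be the support of $N'$. Let $E_1+\dots+E_t$ be one of its chains, where $E_t$ meets the strict transform of $\Delta$. The residue sequences
$$0\to\Omega_{E_i}(\log(D_1-E_i))\to V_1|_{E_i}\to\CO_{E_i}\to0$$
show that $V_1|_{E_1}\simeq\CO\oplus\CO(-1)$, and that $V_1|_{E_i}$ is trivial for $i>1$. A nowhere vanishing section on $E_1$ therefore extends along the chain without acquiring zeros. Exterior product with these sections gives a surjection $V_1|_T\to\det V_1|_T$.

Put $q=p^n$ and $\Lambda=q(K_{Y_1}+D_1)$. Pulling back by $\Fr^n$, we get a surjection $\Fr^{n*}V_1\to\CO(\Lambda)|_{qT}$. The divisor $R_n=\lfloor qN'\rfloor$ satisfies $0\leq R_n\leq qT$, so we may define a vector bundle
$$W'_n:=\ker\big(\Fr^{n*}V_1\to\CO(\Lambda)|_{R_n}\big).$$
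Its total Chern class is
$$\big(1+\Lambda+q^2c_2(V_1)\big)\,\frac{1+\Lambda-R_n}{1+\Lambda}=1+(\Lambda-R_n)+q^2c_2(V_1).$$
By \eqref{C2} and \eqref{NEG},
$$\lim_{n\to\infty}\delta(W'_n)/q^2=P^2+N''^2-4c_2(V_1)\geq\vol(X)-3r-4(e(X)-r).$$
Let $W_n$ be the pull-back of $W'_n$ to $Y$. It agrees with $\Fr^{n*}\Omega_Y(\log D)$ outside the curves contracted by $g$, and $P$ has degree zero on these curves.\qed

\subsection{Proof of Proposition \ref{LOW}}

Put $L=k(X)$ and $L'=k(Y')$. If $L'\subset L^p$, replace $L'$ by $L'^{1/p}$. This replaces $(Y',D')$ by a Frobenius twist and does not change volumes. So we may assume that there is $f\in L'\setminus L^p$.

Put $L_i=L'L^{p^i}$ and let $n$ be minimal with $L_n=L'$. We have $L_{i+1}=L'L_i^p$, and this field contains $f\notin L_i^p$. Hence $[L_i:L_{i+1}]=p$ for $i<n$. Let $\CG_i$ be the foliation on $L_i$ with field of constants $L_{i+1}$. For $0<i<n$, let $\CG'_i$ be the one with field of constants $L_{i-1}^p$. As $f$ lies in $L_{i+1}$ but not in $L_{i-1}^p$, we have $\CG_i\neq\CG'_i$.

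Let $Z_i$ be the normalisation of $Y'$ in $L_i$ and let $D_i$ be $\epsilon$ times the reduced preimage of $D'$. The $Z_i$ are $\mQ$-factorial, being purely inseparable over a smooth surface. There is a birational morphism $\mu:Z_0\to X$, and $D_0$ is $\epsilon$ times its exceptional divisor. Pull all classes back to $Z_0$ and put $\kappa_i=K_{Z_i}+D_i$. Lemma \ref{FOL} (c) gives
$$\kappa_{i+1}=\kappa_i+(p-1)K_{\CG_i,D_i},\qquad p\kappa_{i-1}=\kappa_i+(p-1)K_{\CG'_i,D_i}.$$
By Lemma \ref{FOL} (a), $K_{\CG_i,D_i}+K_{\CG'_i,D_i}\succeq\kappa_i$. Thus $\kappa_{i+1}-\kappa_i\succeq p(\kappa_i-\kappa_{i-1})$. Summing, we get for $n>0$
$$\kappa_n\succeq\kappa_0+(p^n-1)K_{\CG_0,D_0}.$$
If $n=0$ or $\CG_0\neq\CF$, then (i) and Lemma \ref{FOL} (a) give $\kappa_n\succeq\mu^*(p^nA+B)$. Otherwise $\CF$ is $p$-closed, $n\geq1$, and (i) and (ii) give $\kappa_n\succeq\mu^*(p^nB)$. A nef class $M$ on $Z_0$ is the pull-back of a nef class on $Y'$ of square $M^2/p^n$. Since adding a pseudoeffective class does not lower the volume, the proposition follows.\qed

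\section{Proofs of Theorem \ref{THA} and Corollary \ref{COR}}\label{pTHA}

{\it Proof of Theorem \ref{THA}.} Suppose that $v=\vol(X)>\beta_p\max(e(X),0)$. Then $v-4e(X)>(1-4/\beta_p)v$. By Propositions \ref{BUN} and \ref{STEP}, $X$ has a quotient $X_1$ of degree $p$ with
$$\vol(X_1)\leq(4/\beta_p)\vol(X)\leq\tfrac89\vol(X),\qquad e(X_1)=e(X).$$
We repeat this for as long as the required inequality fails. If $e(X)>0$, the process clearly stops.

For $e(X)\leq0$ we use Alexeev's theorem, which is valid in every characteristic (\cite[Th. 8.2]{Al}, \cite[Th. 2]{HK}). It says that the numbers $(K_Z+\Delta)^2$, for projective log canonical surface pairs with $\Delta$ reduced and $K_Z+\Delta$ ample, satisfy the descending chain condition. Log canonical models exist \cite{Ta}, so every positive $\vol(X)$ is such a number. Hence the process stops in this case too. The same theorem shows that every surface has a volume minimising quotient.\qed

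\smallskip
{\it Proof of Corollary \ref{COR}.} Take $k=\bar k_0$. At each step of the above process, choose a model defined over $k_0$. The Zariski decomposition is Galois invariant. So is the foliation, by the uniqueness in Proposition \ref{STEP}. Hence the quotient $X'$ is defined over $k_0$.

If a resolution of $X'$ is of general type, its canonical model $Z$ is defined over $k_0$ and satisfies $K_Z^2\leq\beta_p\max(N,0)$. The divisor $5K_Z$ is very ample \cite{Ek88,CFHR}. It embeds $Z$ as a non-degenerate surface of degree $25K_Z^2$, in a projective space of dimension at most $25K_Z^2+1$. There are only finitely many such surfaces over $k_0$.\qed

\section{Proof of Theorem \ref{THB}}\label{pTHB}

For (a), let $(Y,D)$ be a model, with morphism $\mu:Y\to X$. Apply Proposition \ref{STEP} with $P=\mu^*K_X$, $n=0$ and $W=\mu^*T_X^\vee$.

We turn to (b). Let $S$ be an abelian surface and let $\varpi$ be a non-zero invariant $2$-form. Let $H$ be $p$ times a very ample divisor, so that every positive multiple of $H$ generates $p$-jets. Put
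$$B=(p-1)H,\qquad M=(p+1)H.$$
In local computations we trivialise $\CO(H)$. For $\partial\in H^0(S,T_S(B))$, formula \eqref{HOCH} shows that
$$s:=\varpi(\partial,\partial^p)$$
is a global section of $\CO((p+1)B)=\CO((p-1)M)$. Let $\Delta$ be its zero scheme. Since $[\partial,\partial^p]=0$, taking the Lie derivative gives $\partial s={\rm div}(\partial)\,s$. In particular $\partial s\in(s)$.

\begin{lemma}\label{GEN}
For general $\partial$, the scheme $\Delta$ is a reduced curve and $\partial$ has exactly $B^2$ zeros. At each zero, the linear part of $\partial$ is invertible and $\Delta$ has an ordinary node.
\end{lemma}
\begin{proof}
Near a point $Q$ where $\partial$ does not vanish, we may choose coordinates in which $\partial$ is a unit times
\begin{equation}\label{NF}
\partial_0=\partial_y+f\partial_x,\qquad f=\sum f_{i,j}x^iy^j,\quad f_{0,0}=0.
\end{equation}
Then $s$ is a unit times $s_0=\partial_0^{p-1}f$. The value $s_0(Q)$ is $-f_{0,p-1}$ plus a polynomial in the $f_{i,j}$ with $i+j<p-1$. The value $\partial_xs_0(Q)$ is $-f_{1,p-1}$ plus a polynomial in those with $i+j<p$. So the condition $s(Q)=ds(Q)=0$ has codimension at least two among the $p$-jets not vanishing at $Q$. The jets vanishing at $Q$ also have codimension two. Hence for general $\partial$ the set $\{s=ds=0\}$ is finite, and $\Delta$ is a reduced curve.

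Consider next the jets vanishing at $Q$ whose linear part has eigenvalues $\lambda_1,\lambda_2$ with $\lambda_1\lambda_2^p=\lambda_1^p\lambda_2$. They have codimension three, so a general $\partial$ avoids them at every point. At a zero of $\partial$ the linear part is then invertible and diagonalisable. In suitable coordinates, the leading term of $s$ is $(\lambda_1\lambda_2^p-\lambda_1^p\lambda_2)xy$. The number of zeros is $c_2(T_S(B))=B^2$.
\end{proof}

Fix such a $\partial$.

\begin{lemma}\label{PHI}
There is $\phi\in H^0(S,\CO(pM))$ such that $\partial\phi\in(s)$, and such that $d\phi\neq0$ at every singular point of $\Delta$ that is not a zero of $\partial$.
\end{lemma}
\begin{proof}
For $\eta\in H^0(S,\Omega_S(2pH))$, put
$$\phi=\eta(\partial^p)-\partial^{p-1}(\eta(\partial)).$$
Applying \eqref{HOCH} to an indeterminate $t$ with $\partial t=u$ gives
$$(g\partial)^{p-1}(gu)=g^p\partial^{p-1}u+(g\partial)^{p-1}(g)\,u.$$
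Hence $\phi$ is multiplied by $g^p$ when $\partial$ is replaced by $g\partial$. The same happens when $\eta$ is replaced by $g^p\eta$. So $\phi$ is a global section of $\CO(pB+2pH)=\CO(pM)$. We have
$$\partial\phi=\partial(\eta(\partial^p))-\partial^p(\eta(\partial))=d\eta(\partial,\partial^p)\in(s).$$
The value $d\phi(Q)$ depends linearly on the $p$-jet of $\eta$ at $Q$. For the vector field \eqref{NF}, the form $\eta=xy^{p-1}dy$ gives $\phi\equiv x$ modulo $(x,y)^2$. So a general $\eta$ works at all of the finitely many points in question.
\end{proof}

The vector field $\partial$ is tangent to $\Delta$ and does not vanish on any component. Hence $\phi$ restricts to a $p$-th power on the normalisation $\tilde\Delta$ of $\Delta$. Choose formal coordinates with $s=x$ at a smooth point of $\Delta$, and with $s=xy$ at a zero of $\partial$. In both cases we can write
$$\phi=\psi^p+st,\qquad\psi,t\in k[[x,y]],$$
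and we put $c=\psi-t$. Replacing $\phi$ by $\phi+\rho^p$, with $\rho\in H^0(S,\CO(M))$, preserves $d\phi$ and replaces $c$ by $c+\rho$. Taking $\rho$ general, we may assume that $c$ is a unit at the zeros of $\partial$ and does not vanish identically on any branch of $\Delta$.

Now define $\pi:X\to S$, inside the total space of $\CO(M)$, by
$$z^p+sz=\phi.$$

{\it Singularities.} The morphism $\pi$ is \'etale over $S\setminus\Delta$, and there is exactly one point of $X$ over each point of $\Delta$. There are three cases.
\begin{itemize}
\item Over a singular point of $\Delta$ where $\partial\neq0$, the equation has differential $-d\phi\neq0$. So $X$ is smooth there.
\item Over a zero of $\partial$, put $u=z-\psi$. The equation becomes $u^p+xy(u+c)=0$, a singularity of type $A_{p-1}$.
\item Over a smooth point $Q$ of $\Delta$, it becomes $u^p+x(u+c)=0$. Let $m_Q$ be the order of $c(0,y)$. If $m_Q=0$, then $X$ is smooth. Otherwise write $c=c(0,y)+xc'$ and $w=u+c$. The equation is then
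$$xw+w^p-x^pc'^p=c(0,y)^p.$$
The left-hand side is a quadratic form in $x,w$ over $k[[x,y,w]]$ with unit discriminant. By Hensel's lemma it is a product of two independent linear forms. So the singularity has type $A_{pm_Q-1}$.
\end{itemize}
Thus $X$ is normal. It is connected because $\pi$ is finite, flat and totally ramified over $\Delta$. So $X$ is a surface with rational double points.

{\it Chern numbers.} The dualising sheaf of $X$ is locally generated by $\pi^*\varpi/s$. Thus $K_X=(p+1)\pi^*B$, which is ample. The derivation $\partial$ extends to $k(X)$, and
$$\partial z=(\partial\phi-z\,\partial s)/s$$
is regular. So $\partial$ and $\partial^p$ are derivations of $\CO_X$. Since $(\pi^*\varpi/s)(\partial,\partial^p)=1$, they form a basis of $T_X$ on the smooth locus, and hence everywhere, as $T_X$ is reflexive. By \eqref{HOCH} there is an exact sequence
$$0\to\CO(-\pi^*B)\to T_X\to\CO(-p\,\pi^*B)\to0.$$
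Therefore $K_X^2=(p+1)^2(\pi^*B)^2$ and $c_2(T_X)=p\,(\pi^*B)^2$. This is the required equality.

{\it Minimality of the volume.} The foliation $\CF$ spanned by $\partial$ is not $p$-closed. We apply Proposition \ref{LOW} with $\epsilon=1$, and with $p\,\pi^*B$ and $\pi^*B$ in the roles of $A$ and $B$. The first half of (i) holds because rational double points are canonical.

For the second half, consider the form $\theta=i_\partial(\pi^*\varpi)/s$. It annihilates $\CF$ and defines a map $\CO(p\,\pi^*B)\to\Omega_X$ on the smooth locus. Every singular point of $X$ lies over a point where $\Delta$ has normal crossings. Near such a point $i_\partial\varpi/s$ is a section of $\Omega_S(\log\Delta)$, because $\partial$ is tangent to $\Delta$. Logarithmic forms pull back to logarithmic forms, so $\theta$ has at most logarithmic poles along every exceptional divisor over $X$. This proves (i).

It follows that every quotient $X'$ satisfies, for some $n\geq0$,
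$$\vol(X')\geq\frac{(p^{n+1}+1)^2}{p^n}(\pi^*B)^2\geq(p+1)^2(\pi^*B)^2=\vol(X).$$
This proves (b).\qed

\section{Proof of Theorem \ref{THC}}\label{pTHC}

\subsection{Proof of (a)}

We keep the notation of section \ref{pTHB} and estimate $e(X)$. On $\tilde\Delta$, let $\psi$ be the $p$-th root of $\phi$. Then $\sigma=d\phi-\psi\,ds$ is a well defined section of the pull-back of $\Omega_S(pM)$ to $\tilde\Delta$. It annihilates $\partial$, so $\sigma=h\cdot i_\partial\varpi$ for a rational section $h$ of $\CO(pM-B)$ on $\tilde\Delta$.

Over the singular points of $\Delta$ where $\partial\neq0$, we have $\sigma=d\phi\neq0$, so $h$ is a unit. Elsewhere $\sigma=-c\,ds$. At a zero of $\partial$, both $ds$ and $i_\partial\varpi$ vanish to order one on each branch, so $h$ is again a unit. At a smooth point $Q$, the order of $h$ is $m_Q$. Put $m_Q=1$ at the zeros of $\partial$. Then
$$m:=\sum_Qm_Q=(pM-B)\cdot\Delta+B^2=p(p-1)(p^2+p+2)H^2.$$

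Let $\tilde X$ be the minimal resolution of $X$. We have $\chi(\CO_{\tilde X})=\sum_{i=0}^{p-1}i^2M^2/2$ and $K_{\tilde X}^2=p(p-1)^2M^2$. Noether's formula gives $c_2(\tilde X)=p^2(p-1)M^2$. Moreover
$$e(X)=c_2(\tilde X)-\sum_{m_Q>0}(pm_Q-1).$$
Hence $e(X)\geq c_2(\tilde X)-pm=p^2B^2>0$, and
$$e(X)\leq c_2(\tilde X)-(p-1)m=2p(p-1)(p^2+1)H^2.$$
As $\vol(X)=p(p^2-1)^2H^2$, we obtain
$$\frac{\vol(X)}{e(X)}\geq\frac{(p+1)(p^2-1)}{2(p^2+1)},$$
which exceeds $p/2$ for $p\geq3$. Since $X$ is volume minimising, this proves (a).\qed

\subsection{Proof of (b)}

Assume that $p>320$. We start from the fibrations of Kodaira and Atiyah \cite{Kod,At}. Let $\Gamma$ be a connected \'etale double cover of a hyperelliptic curve, with involution $\iota$. The integer $\gamma=2g(\Gamma)-2$ can be any positive multiple of $4$, and there is a morphism $x:\Gamma\to\mP^1$ of degree $4$.

Let $u:C_0\to\Gamma$ be the connected \'etale cover induced by multiplication by $2$ on the Jacobian of $\Gamma$. Let $d$ be its degree and let $g$ be the genus of $C_0$, so that $2g-2=d\gamma$. The graphs $G_1,G_2$ of $u$ and $\iota u$ are disjoint. Their sum has even degree on both rulings of $C_0\times\Gamma$, and induces a homomorphism of Jacobians that is divisible by $2$. So $G_1+G_2$ is divisible by $2$ in the Picard group, and there is a double cover $Y_0\to C_0\times\Gamma$ branched along it. The surface $Y_0$ is smooth over $C_0$.

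Let $C\to C_0$ be the $k$-linear Frobenius morphism of degree $p$, and put $X_0=Y_0\times_{C_0}C$. The class $A=K_{X_0/C}$ is the pull-back of $K_\Gamma+(G_1+G_2)/2$. It is nef, because $K_\Gamma\cdot G_i=-G_i^2=d\gamma$. Let $T$ and $U$ be the fibre classes of $X_0\to C$ and of $x:X_0\to\mP^1$. On $X_0$ we have
$$A^2=3pd\gamma,\quad A\cdot T=2\gamma+2,\quad A\cdot U=8pd,\quad T\cdot U=8,$$
and $e(X_0)=d\gamma(2\gamma+2)$. If $y$ is a local coordinate on $C$, then $d/dy$ lifts to a vector field $\partial$ on $X_0$ that kills the functions coming from $Y_0$.

Let $L$ be a line bundle of degree $2g$ on $C$. Let $H\equiv U+2gT$ be the pull-back to $X_0$ of $\CO(1)\boxtimes L$ on $\mP^1\times C$. Let $f$ be the pull-back of a general section of $\CO(2)\boxtimes L^2$, and let $R$ be its divisor.

The differential of $X_0\to\mP^1\times C$ has rank at least one everywhere, and rank two outside a curve. So the usual dimension count shows that $R$ is smooth. Since $L^2$ generates $2$-jets, the condition $f=\partial f=\partial^2f=0$ has codimension three at each point, so it holds nowhere. Hence the number of points where $f=\partial f=0$ is
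$$R\cdot(R+d\gamma T)=128g+16d\gamma<160g.$$

Let $X$ be the smooth double cover $z^2=f$ of $X_0$. We use the same letters for classes pulled back to $X$. Put $B=H+K_C$. Then $B$ is ample, and so is $K_X=A+B$. We have
\begin{align*}
c_2(X)&=2e(X_0)-e(R)\\
&=4d\gamma(\gamma+1)+128g+16pd+8g(\gamma+1)+16d\gamma\\
&=d\,(8\gamma^2+16p+O(\gamma)),
\end{align*}
where the implied constant is absolute.

Let $\CF$ be the foliation on $X$ spanned by $\partial$. It is locally generated by $\xi=2z\partial+(\partial f)\partial_z$, whose zeros are the points where $z=\partial f=0$. At such a point $y$ and $z$ are coordinates, and the linear part of $\xi$ is invertible because $\partial^2f\neq0$. In particular $K_{\CF,0}=B$ and $N_{\CF,0}=A$ on $X$.

If $L_0$ has degree $2g$ on $C_0$, then $\CO(160)\boxtimes L_0$ has $161(g+1)$ independent sections on $\mP^1\times C_0$. Choose a non-zero one that vanishes at the images of all the zeros of $\xi$, and let $\Theta$ be its divisor on $X$. The local equations of $\Theta$ coming from $\mP^1\times C_0$ are killed by $\xi$. The class
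$$B':=B-\Theta/p\equiv(1-160/p)\,U+d\gamma\,T$$
is nef. On $X$ we have $B'^2\geq16d\gamma$ and $A^2=6pd\gamma$.

We apply Proposition \ref{LOW} to $A$ and $B'$, with $\epsilon=0$. Condition (i) holds because $X$ is smooth, so that regular forms pull back to regular forms. For (ii), let $E$ be an exceptional prime divisor over a point $Q\in X$, with uniformiser $t$. Write $\xi=t^j\xi_E$, where $\xi_E$ generates $\CF\cap T_Z$ at the generic point of $E$. The coefficient of $E$ in $K_{\CF,0}-\mu^*B$ is $-j$, so we must show that $j\leq\ord_E(\Theta)/p$.

If $\xi(Q)\neq0$, then $\xi$ takes some regular function to a unit, and $j\leq0$. Suppose that $\xi(Q)=0$, and let $\mathfrak m$ be the maximal ideal at $Q$. Take $a\in\mathfrak m$ with $\ord_E(a)$ minimal. As the linear part of $\xi$ is invertible, $a\equiv\xi a'$ modulo $\mathfrak m^2$ for some $a'\in\mathfrak m$. Then
$$\ord_E(\xi a')=\ord_E(a)\leq\ord_E(a').$$
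This excludes $j\geq2$, and it excludes $j=1$ if $E$ is invariant. If $E$ is not invariant, every non-zero function killed by $\xi$ has order divisible by $p$ along $E$. Since $\Theta$ passes through $Q$, we then have $\ord_E(\Theta)\geq p$. This proves (ii).

Proposition \ref{LOW} now shows that $\vol(K_Y)\geq\min(A^2,pB'^2)=6pd\gamma$ for every resolution $Y$ of a quotient of $X$. Choose $\gamma=\sqrt p+O(1)$. Then
$$\frac{\vol(K_Y)}{c_2(X)}\geq\frac{6p\gamma}{8\gamma^2+16p+O(\gamma)}=\Big(\frac14+o(1)\Big)\sqrt p,$$
which proves (b).\qed

\end{document}
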